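\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
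\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Group factors are not classifiable by countable structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L36, 03E15, 20E08, 37A20}
\keywords{Group von Neumann algebras, Borel reducibility, fundamental groups}

\begin{abstract}
We encode every ergodic measure-preserving action of an amenable group on a non-atomic space in the von Neumann algebra of an ICC group.
It follows that group factors are not classifiable by countable structures, which answers a question asked by Sasyk-T\"ornquist in 2009.
It also follows that all countable subgroups of $\R_+$, and many uncountable ones, are fundamental groups of group factors.
\end{abstract}

\maketitle


\section{Introduction}

Throughout, discrete groups are countable and von Neumann algebras have separable predual.
The von Neumann algebra $LG$ of an infinite discrete group $G$ is a ${\rm II}_1$ factor exactly when $G$ is ICC, and we then call it a {\it group factor}.
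Two discrete groups are {\it $W^*$-equivalent} if their von Neumann algebras are isomorphic.
An equivalence relation on a standard Borel space is {\it classifiable by countable structures} if there is a Borel assignment of countable structures in a fixed countable language, such as graphs or fields, to the points of the space, under which equivalence corresponds exactly to isomorphism.

Sasyk-T\"ornquist \cite{st} proved that ${\rm II}_1$ factors admit no such classification, by means of the group-measure-space construction.
For group factors they obtained a lower bound of another kind: the isomorphism relation of any class of countable structures is Borel reducible to $W^*$-equivalence.
In Problem 7 of \cite{st-survey}, they asked whether $W^*$-equivalence of discrete groups is itself classifiable by countable structures.
A discrete group is a countable structure, so a negative answer requires many isomorphisms between the factors of non-isomorphic groups, together with exact control of when they occur.
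Striking isomorphisms are known for amenable groups (\cite{connes-inj}), and have recently been obtained for free groups (\cite{openai}) and for some groups with property (T) (see \cite{zhou}), but they do not decide the question.

We answer it in the negative through the construction below.
Let $\alpha$ and $\beta$ be measure-preserving actions of a discrete group $\Lambda$ on $(Y, \eta)$ and $(Y', \eta')$, respectively.
For $t>0$, a {\it conjugacy of modulus $t$} from $\alpha$ to $\beta$ is a $\Lambda$-equivariant non-singular isomorphism $f\colon Y\to Y'$ with $\eta'(f(U))=t\eta(U)$ for all measurable $U\subset Y$.
We write $M^t$ for the amplification of a ${\rm II}_1$ factor $M$ by $t$.

\begin{thm}\label{thm-main}
Let $\Lambda$ be an infinite amenable discrete group.
To each ergodic measure-preserving action $\alpha$ of $\Lambda$ on a non-atomic standard $\sigma$-finite measure space of total measure $1$ or $\infty$, one can associate an ICC group $G_\alpha$ so that for any two such actions $\alpha$, $\beta$ and any $t>0$, the following are equivalent:
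\begin{enumerate}
\item[(i)] The factors $LG_\alpha$ and $(LG_\beta)^t$ are isomorphic.
\item[(ii)] There is a conjugacy of modulus $t$ from $\alpha$ to $\beta$.
\end{enumerate}
\end{thm}

For $\Lambda=\Z$ acting on a probability space, we carry out the construction in a Borel way.
Combined with the theorem of Hjorth \cite{hjorth} and Foreman-Weiss \cite{fw} that ergodic transformations are not classifiable by countable structures, this solves the Sasyk-T\"ornquist problem.

\begin{thm}\label{thm-borel}
Conjugacy of ergodic measure-preserving transformations of a non-atomic standard probability space is Borel reducible to $W^*$-equivalence of ICC groups.
In particular, $W^*$-equivalence is not classifiable by countable structures.
\end{thm}

The case of infinite measure bears on the question of Murray-von Neumann \cite{mvn} about the possible values of the {\it fundamental group} $\cF(M)=\{\, t>0\mid M^t\simeq M\,\}$.
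Popa-Vaes \cite{pv} introduced the class $\mathcal{S}_{\rm centr}$, which in multiplicative notation consists of the groups of moduli of self-conjugacies of free, ergodic, infinite-measure-preserving actions of amenable groups on non-atomic standard spaces.
Relying on work of Aaronson and Nadkarni, they showed that it contains all countable subgroups of $\R_+$ and uncountable subgroups of every Hausdorff dimension in $(0, 1)$ (\cite[Section 2]{pv}).
Taking $\alpha=\beta$ in Theorem \ref{thm-main}, we obtain:

\begin{cor}\label{cor-fg}
Every group in $\mathcal{S}_{\rm centr}$ is equal to $\cF(LG)$ for some ICC group $G$.
In particular, this holds for every countable subgroup of $\R_+$, and the fundamental group of a group factor can have any Hausdorff dimension in $(0, 1)$.
\end{cor}

\begin{rem}
Arbitrary countable fundamental groups were realized by Popa \cite{popa-sr} with crossed products, and by Ioana-Peterson-Popa \cite{ipp} with free products of amplifications.
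The class $\mathcal{S}_{\rm centr}$ was realized in \cite{pv} with group-measure-space factors.
Suzuki \cite{suzuki} recently found twisted group factors with property (T) and non-trivial fundamental group.
For untwisted group factors, the values $\R_+$ (\cite{mvn}, \cite{rad}) and $\{ 1\}$ (\cite{popa-betti}) are well known to occur.
We are not aware of an earlier example with any other value.
\end{rem}

\begin{rem}
If $\alpha$ preserves an infinite measure, then every amplification of $LG_\alpha$ is again a group factor, as one sees by rescaling the measure.
The groups $G_\alpha$ are not finitely generated, and we make no claim about finitely generated groups.
\end{rem}

Our starting point is Kida's construction \cite{kida} of inner amenable groups with no stable action.
His groups are HNN extensions of a property (T) group along two commensurable central subgroups.
The Bass-Serre tree and property (T) together exclude stability, while in an argument of Ozawa included in \cite{kida}, the stable letter is treated as a pair of finite coverings of the dual of the central subgroup.
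We use infinitely many vertex groups, each the product of a property (T) group and an abelian group.
Property (T) and the tree make the union of the duals of their centers into an invariant of the factor.
The stable letters provide two maps, built from double coverings, from this union onto the space on which $\Lambda$ acts.
The graph of the action is then marked in the union by amenable vertex groups.
The rigidity arguments in this scheme are adapted from \cite{ipp}, and the idea of reading a fundamental group off the centralizer of an action is taken from \cite{pv}.

Section \ref{sec-ter} collects notation and standard facts.
Sections \ref{sec-proof} and \ref{sec-borel} are devoted to Theorems \ref{thm-main} and \ref{thm-borel}, respectively.


\section{Terminology}\label{sec-ter}

Null sets are ignored in statements about measurable sets and maps.
We denote by $\N$ the set of positive integers, by $R$ the hyperfinite ${\rm II}_1$ factor, and by $\cZ(M)$ the center of a von Neumann algebra $M$.
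For an inclusion $N\subset M$ and a projection $p\in N$, we have
\begin{equation}\label{eq-corner}
(pNp)'\cap pMp=p(N'\cap M).
\end{equation}
For ${\rm II}_1$ factors $M$ and $N$, we have $M\simeq N^t$ if and only if there is an isomorphism $\theta \colon M\vt \bB(\ell^2)\to N\vt \bB(\ell^2)$ with $\Tr \circ \theta =t\Tr$.

Let $G$ be a discrete group and $\tau$ the trace on $LG$.
For $x\in LG$ with Fourier expansion $\sum_g x(g)u_g$ and for $S\subset G$, we put $\Vert x\Vert_S=(\sum_{g\in S}|x(g)|^2)^{1/2}$.
Let $Q\subset LG$ be a von Neumann subalgebra, whose unit $1_Q$ may differ from $1$, and let $H$ be a subgroup of $G$.
We write $Q\prec LH$ if there are a non-zero projection $q\in Q$, a normal $*$-homomorphism $\varphi \colon qQq\to LH$ and a non-zero partial isometry $v\in q(LG)\varphi(q)$ with $xv=v\varphi(x)$ for all $x\in qQq$.
This never holds if $Q$ is a non-amenable ${\rm II}_1$ factor and $H$ is amenable.
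We use Popa's criterion in the following form (\cite[Theorem 2.1 and Corollary 2.3]{popa-sr}, \cite[Remark 3.3]{vaes}):
If $Q\not\prec LH$ for every $H$ in a countable family of subgroups, then there is a sequence $(y_n)$ of unitaries of $Q$ with $\Vert y_n\Vert_{gH}\to 0$ for all $g\in G$ and all $H$ in the family.

A ${\rm II}_1$ factor $Q$ has {\it property (T)} if there are a finite set $\Omega \subset Q$ and $\ve>0$ such that any Hilbert $Q$-bimodule with a unit vector $\xi$ satisfying $\Vert x\xi -\xi x\Vert <\ve$ for all $x\in \Omega$ has a non-zero central vector.
The factor of an ICC group with property (T) has this property, and so do its corners (\cite{cj}, \cite[Section 4]{popa-betti}).


\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

Fix an enumeration $\Lambda =\{ \lambda_1, \lambda_2,\ldots \}$ with $\lambda_1$ the neutral element.
We first work with a single action $\alpha$ as in Theorem \ref{thm-main}.

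\medskip

\noindent {\bf A model for the action.}
Let $X=(\Z/2)^\N$ with Haar probability measure $\mu$, and let $A<X$ be the group of finitely supported sequences.
The pairing $\langle a, x\rangle =\sum_i a_ix_i\in \Z/2$ identifies $X$ with the dual of $A$.
Put $I=\{ 1\}$ if $\alpha$ preserves a probability measure, and $I=\N$ otherwise.
Let $Y=I\times X$, let $\eta$ be the product of the counting measure and $\mu$, and set
\[\cR=\{\, ((m, x), (n, x+a))\mid m, n\in I,\ x\in X,\ a\in A\,\}.\]
The orbit equivalence relation of $\alpha$ is hyperfinite (\cite{cfw}).
By Dye's theorem \cite{dye}, after a conjugacy of modulus $1$, we may assume that $\alpha$ is an action on $(Y, \eta)$ whose orbit equivalence relation is $\cR$.

For a measurable set $U\subset X$ and $i\in \N$, let $U[i]$ be the union of the cylinders $C$ of length $i$ with $\mu(U\cap C)>\mu(C)/2$.
Put $U[0]=\emptyset$, and for $l\in \N$, put
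\[K_l(U)=\Bigl(\, \bigcap_{i\geq l}U[i]\Bigr)\setminus U[l-1].\]
These sets are compact and pairwise disjoint.
By the martingale convergence theorem, their union is $U$ up to a null set.
We set $J=\N \times I\times I\times A\times \N$, and for $j=(d, m, n, a, l)\in J$, we define the compact set
\[K_j=K_l(\{\, x\in X\mid \alpha(\lambda_d)(m, x)=(n, x+a)\,\}).\]

Let $B=A\oplus \Z/2$, with dual $\hat{B}=X\times \Z/2$.
Let $W=J\times \hat{B}$, and let $\omega$ be the product of the counting measure and the Haar probability measure.
Define $s_1, s_2\colon W\to Y$ by
\[s_1(j, x, \ve)=(m, x),\qquad s_2(j, x, \ve)=(n, x+\ve a)\qquad \text{for}\ j=(d, m, n, a, l).\]
For $d\in \N$, let $W_d$ be the union of the sets $\{ j\}\times K_j\times \{ 1\}$ over all $j$ with first entry $d$.
Let $W_\infty$ be the complement of $\bigcup_{d\in \N} W_d$.
The following hold:
\begin{enumerate}
\item[(W1)] For $k=1, 2$ and measurable $U\subset W$, we have $\omega(U)=\frac{1}{2}\int_Y|U\cap s_k^{-1}(y)|\, d\eta(y)$.
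\item[(W2)] For $d\in \N$, the map $s_1\colon W_d\to Y$ is bijective, and $s_2=\alpha(\lambda_d)\circ s_1$ on $W_d$.
\item[(W3)] The map $(s_1, s_2)$ sends $W_\infty$ onto $\cR$, and its fibers are countably infinite.
\end{enumerate}
The first two are immediate.
For the third, note that for given $m$, $n$, $a$ and $x$, the point $((1, m, n, a, l), x, 1)$ lies in $W_\infty$ for all but at most one $l$.

\medskip

\noindent {\bf A rigid group.}
The next lemma provides a group $\Gamma$ and three subgroups, which are fixed once and for all, independently of $\alpha$.

\begin{lem}\label{lem-gamma}
There are an ICC group $\Gamma$ with property (T) and amenable subgroups $\Gamma_0$, $\Gamma_1$, $\Gamma_2$ of $\Gamma$ such that
\begin{enumerate}
\item[(a)] $\cF(L\Gamma)=\{ 1\}$, and every automorphism of $L\Gamma$ is inner; and
\item[(b)] if $\gamma \in \Gamma$ and $\gamma \Gamma_l\gamma^{-1}$ contains a finite index subgroup of $\Gamma_k$, then $k=l$ and $\gamma \in \Gamma_k$.
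\end{enumerate}
\end{lem}

\begin{proof}
Chifan-Ioana-Osin-Sun constructed an ICC group $\Gamma$ with property (T) which satisfies (a), and which has an abelian normal subgroup whose quotient $\bar{\Gamma}$ is an infinite, ICC, non-parabolic subgroup of a finitely generated relatively hyperbolic group (\cite[Corollary 2.10 and Theorem 2.11]{cios}, with $Q$ trivial).
Being neither parabolic nor virtually cyclic, $\bar{\Gamma}$ is acylindrically hyperbolic (\cite[Theorem 1.1 and Proposition 5.2]{osin}).
It therefore has a hyperbolically embedded family of three infinite virtually cyclic subgroups $\bar{\Gamma}_0$, $\bar{\Gamma}_1$, $\bar{\Gamma}_2$ (\cite[Theorem 6.8 and Corollary 6.12]{dgo}).
By \cite[Proposition 4.33]{dgo}, the group $\bar{\Gamma}_k\cap g\bar{\Gamma}_lg^{-1}$ is finite unless $k=l$ and $g\in \bar{\Gamma}_k$.
The preimages $\Gamma_k$ of $\bar{\Gamma}_k$ in $\Gamma$ are amenable and satisfy (b).
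\end{proof}

We put $P=L\Gamma$ and $P_k=L\Gamma_k$.

\medskip

\noindent {\bf Marking a compact set by an amenable group.}
On each non-trivial finite subgroup $F$ of $B$, fix a multiplication which makes $F$ a field.
Let $V_F=\bigoplus_\N (F\times F)$, and define a bi-additive map $\phi_F\colon V_F\times V_F\to F$ by
\[\phi_F((p_i, q_i)_i, (p_i', q_i')_i)=\sum_i p_iq_i'.\]
For a compact set $K\subset X$, let $\cO(K)$ be the set of those $F$ whose annihilator $F^\perp <\hat{B}$ is disjoint from $K\times \{ 1\}$.
Then
\begin{equation}\label{eq-cover}
\bigcup_{F\in \cO(K)}F^\perp =\hat{B}\setminus (K\times \{ 1\}).
\end{equation}
Indeed, the groups $F^\perp$ are exactly the proper open subgroups of $\hat{B}$, and $X\times \{ 0\}$ is one of them.
If $x\notin K$, choose a proper open subgroup $X_0<X$ with $(x+X_0)\cap K=\emptyset$.
The subgroup $(X_0\times \{ 0\})\cup ((x+X_0)\times \{ 1\})$ then contains $(x, 1)$ and misses $K\times \{ 1\}$.

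Put $V=\bigoplus_{F\in \cO(K)}V_F$, and let $\phi \colon V\times V\to B$ be the sum of the maps $\phi_F$.
Let $N(K)$ be the set $B\times V$ with the group law
\[(b, v)(b', v')=(b+b'+\phi(v, v'), v+v').\]
Let $S_\infty$ be the group of finitely supported permutations of $\N$.
For $d\in \N$, we set
\[H(K, d)=N(K)\times S_\infty \times \Z/d.\]
This group is locally finite, and contains $B$ as a central subgroup.
We equip $\C^d$ with the uniform tracial state.

\begin{lem}\label{lem-mark}
Put $K'=K\times \{ 1\}$.
There is a trace-preserving isomorphism
\[LH(K, d)\simeq \bigl( L^\infty(K')\vt \C^d\vt R\bigr)\oplus \bigl( L^\infty(\hat{B}\setminus K')\vt L^\infty([0, 1])\vt R\bigr)\]
which is the identity on $LB=L^\infty(\hat{B})$.
\end{lem}

\begin{proof}
The algebra $LH(K, d)$ is hyperfinite and of type ${\rm II}_1$.
It is thus the tensor product of its center with $R$ (\cite[Theorem XVI.1.5]{tak}).
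The center is $\cZ(LN(K))\otimes \C^d$, so it remains to describe $\cZ(LN(K))$ over $L^\infty(\hat{B})$.

Write $u_v=u_{(0, v)}$ and $[v, v']=\phi(v, v')-\phi(v', v)$.
Then $u_vu_{v'}=u_{[v, v']}u_{v'}u_v$.
Let $x=\sum_{v\in V}x_vu_v$ be central, where $x_v\in L^\infty(\hat{B})$.
For every $v'$, the function $x_v$ vanishes at those $\chi \in \hat{B}$ with $\chi([v, v'])\neq 1$.
If the $V_F$-component of $v$ is non-zero, then $[v, V_F]=F$ because $F$ is a field.
Each $\chi \in K'$ is non-trivial on each $F\in \cO(K)$.
Hence $x_v$ vanishes on $K'$ for $v\neq 0$, and $\cZ(LN(K))1_{K'}=L^\infty(K')$.

On the other hand, let $F\in \cO(K)$.
The elements $1_{F^\perp}u_v$ with $v\in V_F$ are central and form a representation of $V_F$.
Together with $L^\infty(F^\perp)$, they generate $L^\infty(F^\perp)\vt LV_F$ with the product trace, and $LV_F$ is diffuse.
By (\ref{eq-cover}), the conditional measures of the spectrum of $\cZ(LH(K, d))$ over $\hat{B}\setminus K'$ are therefore non-atomic.
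By Rokhlin's theorem, an extension of standard measure spaces with non-atomic conditional measures is the product with $[0, 1]$.
\end{proof}

\noindent {\bf The group and its Bass-Serre tree.}
Let $C_0$ be a copy of $J$, and let $C_1$ and $C_2$ be copies of $I$.
For $j=(d, m, n, a, l)\in J$, set
\[c_0(j)=j\in C_0,\qquad c_1(j)=m\in C_1,\qquad c_2(j)=n\in C_2.\]
Put $H_{c_0(j)}=H(K_j, d)$, and put $H_c=A\times S_\infty$ for $c\in C_1\sqcup C_2$.
Fix a transposition $\sigma \in S_\infty$.
We define injective homomorphisms $\iota_{j, k}\colon B\to H_{c_k(j)}$ as follows: $\iota_{j, 0}$ is the inclusion, and for $(b, \delta)\in A\oplus \Z/2$,
\[\iota_{j, 1}(b, \delta)=(b, \sigma^\delta),\qquad \iota_{j, 2}(b, \delta)=(b, \sigma^{\delta +\langle b, a\rangle}).\]

Consider the graph with vertex set $J\sqcup C_0\sqcup C_1\sqcup C_2$ that has one edge $(j, k)$ between $j$ and $c_k(j)$ for each $j\in J$ and $k\in \{ 0, 1, 2\}$.
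It is connected and depends only on $I$.
Fix a maximal subtree of it.
To $j\in J$ we attach a copy $E_j$ of $\Gamma \times B$.
The copy in $E_j$ of an element or a subgroup of $\Gamma \times B$ is indicated by the subscript $j$.
To $c\in C_k$ we attach the amenable group $\Gamma_k\times H_c$.
We define $G=G_\alpha$ as the group generated by these vertex groups and letters $g_{j, k}$, subject to the relations
\[g_{j, k}\, (\gamma, \iota_{j, k}(b))\, g_{j, k}^{-1}=(\gamma, b)_j\qquad \text{for}\ \gamma \in \Gamma_k,\ b\in B,\]
and $g_{j, k}=1$ for the edges $(j, k)$ of the maximal subtree.
This is the fundamental group of a graph of groups with edge groups $\Gamma_k\times B$.

Let $T$ be its Bass-Serre tree (\cite{serre}).
Vertices of $T$ lying over $J$ are called {\it white}, and the others {\it black}.
Let $v_j$ be the white vertex given by the coset $E_j$, and let $w_{j, k}$ be the black vertex given by the coset $g_{j, k}(\Gamma_k\times H_{c_k(j)})$.
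They are joined by an edge with stabilizer $(\Gamma_k\times B)_j$.
The neighbors of $v_j$ are the vertices $hw_{j, k}$ with $h\in E_j$ and $k\in \{ 0, 1, 2\}$.
The neighbors of $w_{i, k}$ are the vertices $gv_j$ with $gw_{j, k}=w_{i, k}$, and
\begin{equation}\label{eq-black}
gw_{j, k}=w_{i, k}\iff c_k(i)=c_k(j)\ \text{and}\ g\in g_{i, k}(\Gamma_k\times H_{c_k(j)})g_{j, k}^{-1}.
\end{equation}
Stabilizers of black vertices are amenable.
Consequently, any subgroup of $G$ fixing two distinct vertices is amenable.

\begin{lem}\label{lem-fix}
If $\Gamma'$ is a finite index subgroup of $\Gamma_k$ and $i\in J$, then $w_{i, k}$ is the only black vertex fixed by $\Gamma'_i$.
\end{lem}

\begin{proof}
Otherwise $\Gamma'_i$ fixes a path $w_{i, k}$, $gv_j$, $w$ with $gw_{j, k}=w_{i, k}$ and $w\neq w_{i, k}$.
By (\ref{eq-black}), we have $g^{-1}(\Gamma_k)_ig=(\Gamma_k)_j$.
The group $g^{-1}\Gamma'_ig$ thus has finite index in $(\Gamma_k)_j$, and it fixes the neighbor $g^{-1}w\neq w_{j, k}$ of $v_j$.
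As a $\Gamma$-set, the set of neighbors of $v_j$ is $\bigsqcup_l\Gamma/\Gamma_l$, so this contradicts Lemma \ref{lem-gamma} (b).
\end{proof}

\noindent {\bf The amplified algebra.}
Let $\cM=LG\vt \bB(\ell^2J)$, with its natural trace $\Tr$.
We call the elements $u_g\otimes e_{ij}$ {\it monomials}.
Let $\cP$ be the weakly closed span of the monomials with $gv_j=v_i$.
For $k=0, 1, 2$, let $\cM_k$ be that of the monomials with $gw_{j, k}=w_{i, k}$, and put $\cP_k=\cP\cap \cM_k$.
These are von Neumann subalgebras containing all $1\otimes e_{jj}$.
The trace-preserving conditional expectation onto each of them kills the monomials outside it.

Put $\cD=\bigoplus_j LB_j\otimes e_{jj}=L^\infty(W, \omega)$.
We regard $P$ as a subalgebra of $\cM$ through $u_\gamma \mapsto \sum_j u_{\gamma_j}\otimes e_{jj}$.
Then
\[\cP=\bigoplus_{j\in J} LE_j\otimes e_{jj}=P\vt \cD,\qquad \cP_k=P_k\vt \cD.\]
By (\ref{eq-black}), the map $u_\gamma \otimes u_h\otimes e_{ij}\mapsto u_{g_{i, k}(\gamma, h)g_{j, k}^{-1}}\otimes e_{ij}$ gives a trace-preserving identification
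\[\cM_k=P_k\vt \cN_k,\qquad \text{where}\quad \cN_k=\bigoplus_{c\in C_k}LH_c\vt \bB(\ell^2(c_k^{-1}(c))).\]
The algebra $\cD$ lies diagonally in $\cN_k$ through the maps $\iota_{j, k}$.

These inclusions can be described without reference to groups.
Lemma \ref{lem-mark} gives
\begin{equation}\label{eq-n0}
\cN_0=\Bigl(\, \bigoplus_{d\in \N}L^\infty(W_d)\vt \C^d\vt R\Bigr)\oplus \bigl( L^\infty(W_\infty)\vt L^\infty([0, 1])\vt R\bigr).
\end{equation}
For $k=1, 2$, we have
\begin{equation}\label{eq-nk}
\cN_k=R\vt \int_Y^\oplus \bB(\ell^2(s_k^{-1}(y)))\, d\eta(y),
\end{equation}
where $\cD=L^\infty(W)$ acts by diagonal operators and the trace is $\tau \otimes \frac{1}{2}\int \Tr \, d\eta$.
To see this, write $LS_\infty=R\otimes \bB(\ell^2(\Z/2))$ so that $u_\sigma$ is the diagonal matrix with entries $(-1)^\ve$.
The summand of $\cN_2$ indexed by $n\in C_2$ becomes $R\vt L^\infty(X)\vt \bB(\ell^2(\Z/2\times c_2^{-1}(n)))$.
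For $j=(d, m, n, a, l)$, the element $u_{\iota_{j, 2}(b, \delta)}\otimes e_{jj}$ is diagonal, and its $(\ve, j)$-entry at $x\in X$ is
\[(-1)^{\langle b, x\rangle +\ve(\delta +\langle b, a\rangle)}=(-1)^{\langle b, x+\ve a\rangle +\delta \ve}.\]
This is the value of the character $(b, \delta)$ at $(x+\ve a, \ve)$.
The map $(\ve, j)\mapsto (j, x+\ve a, \ve)$ is a bijection onto $s_2^{-1}(n, x)$, which proves (\ref{eq-nk}) for $k=2$.
For $k=1$, replace $a$ by $0$ in this computation.

\begin{lem}\label{lem-comm}
We have $P'\cap \cM=\cD$.
For each $k$, the algebra $\cM_k$ is generated by $P_k$ and $P_k'\cap \cM$.
Moreover, $G$ is ICC.
\end{lem}

\begin{proof}
Let $\Sigma$ be $\Gamma$ or $\Gamma_k$, and let $x=(x_{ij})\in \cM$ commute with $L\Sigma$.
The square-summable function $g\mapsto x_{ij}(g)$ is invariant under $g\mapsto \gamma_ig\gamma_j^{-1}$ for $\gamma \in \Sigma$.
If $x_{ij}(g)\neq 0$, then there is a finite index subgroup $\Gamma'<\Sigma$ with $g\gamma_jg^{-1}=\gamma_i$ for all $\gamma \in \Gamma'$.

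If $\Sigma =\Gamma$, then the non-amenable group $\Gamma'_i$ fixes $v_i$ and $gv_j$.
Hence $i=j$ and $g\in E_j$, and $g\in B_j$ because $\Gamma$ is ICC.
Thus $x\in \cD$.
If $\Sigma =\Gamma_k$, then $\Gamma'_i$ fixes $gw_{j, k}$, so $gw_{j, k}=w_{i, k}$ by Lemma \ref{lem-fix}.
Thus $\cN_k\subset P_k'\cap \cM\subset \cM_k$, and the second assertion follows.

By (\ref{eq-nk}), for $k=1, 2$, we have
\begin{equation}\label{eq-base}
\cD\cap \cM_k'=\{\, \varphi \circ s_k\mid \varphi \in L^\infty(Y)\,\}.
\end{equation}
A central element of $\cM$ is therefore of the form $\varphi_1\circ s_1=\varphi_2\circ s_2$.
By (W2), we have $\varphi_1=\varphi_2\circ \alpha(\lambda)$ for all $\lambda \in \Lambda$, and ergodicity shows that the element is scalar.
Hence $LG$ is a factor.
\end{proof}

We next verify that $\cM$ is the amalgam of $\cP$ with the three algebras $\cM_k$ over the algebras $\cP_k$.
Descriptions of this kind are standard (compare \cite{ueda}).
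A {\it reduced word} is a product $a_0x_1a_1\cdots x_na_n$ with $n\geq 1$, where $a_p\in \cP$, $x_p\in \cM_{k_p}$, $E_{\cP_{k_p}}(x_p)=0$, and $E_{\cP_{k_p}}(a_p)=0$ whenever $1\leq p<n$ and $k_p=k_{p+1}$.

\begin{lem}\label{lem-free}
The algebras $\cP$, $\cM_0$, $\cM_1$, $\cM_2$ generate $\cM$, and $E_\cP$ vanishes on reduced words.
\end{lem}

\begin{proof}
Let $u_g\otimes e_{ij}$ be a monomial outside $\cP$.
The geodesic from $v_i$ to $gv_j$ begins with $v_i$, $hw_{i, k}$, $hfv_{i'}$, where $h\in E_i$ and $fw_{i', k}=w_{i, k}$.
With $g'=(hf)^{-1}g$, we have
\[u_g\otimes e_{ij}=(u_h\otimes e_{ii})(u_f\otimes e_{ii'})(u_{g'}\otimes e_{i'j}).\]
The first factor is in $\cP$, the second is in $\cM_k$, and $\dist(v_{i'}, g'v_j)=\dist(v_i, gv_j)-2$.
The first assertion follows by induction.

For the second, by linearity and normality in each letter, we may assume that the letters are monomials with non-zero product, say $a_p=u_{h_p}\otimes e_{j_pj_p}$ and $x_p=u_{f_p}\otimes e_{j_{p-1}j_p}$.
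Put $r_p=h_0f_1h_1\cdots f_ph_p$, and consider the vertices
\[y_p=r_pv_{j_p},\qquad z_p=r_{p-1}w_{j_{p-1}, k_p}=r_{p-1}f_pw_{j_p, k_p}.\]
Then $y_0, z_1, y_1,\ldots, z_n, y_n$ is a path in $T$.
We have $y_{p-1}\neq y_p$ since $x_p\notin \cP$.
We have $z_p\neq z_{p+1}$ since equality would mean that $k_p=k_{p+1}$ and $a_p\in \cP_{k_p}$.
The path does not backtrack, so $r_nv_{j_n}\neq v_{j_0}$.
The product $u_{r_n}\otimes e_{j_0j_n}$ is thus a monomial outside $\cP$.
\end{proof}

\noindent {\bf From conjugacies to isomorphisms.}
Let $\beta$ be a second action.
Superscripts $\alpha$ and $\beta$ will distinguish the objects attached to the two actions.

\begin{prop}\label{prop-suff}
If there is a conjugacy $f$ of modulus $t$ from $\alpha$ to $\beta$, then there is an isomorphism $\theta \colon \cM^\alpha \to \cM^\beta$ with $\Tr \circ \theta =t\Tr$.
\end{prop}

\begin{proof}
The set $I$ is the same for the two actions.
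Since both generate $\cR$, the map $f\times f$ preserves $\cR$.
We define a bijection $\Phi \colon W^\alpha \to W^\beta$.
On $W_d^\alpha$, let it be the map onto $W_d^\beta$ that corresponds to $f$ under the bijections $s_1$ of (W2).
By (W3) and the Lusin-Novikov theorem, $W_\infty^\alpha$ and $W_\infty^\beta$ are both Borel isomorphic to $\cR \times \N$ over $\cR$.
On $W_\infty^\alpha$, let $\Phi$ correspond to $f\times f\times {\rm id}$.
Then $s_k\circ \Phi =f\circ s_k$ for $k=1, 2$, where for $k=2$ on $W_d^\alpha$ we use equivariance of $f$.
By (W1), $\Phi$ scales $\omega$ by $t$.

Let $\theta \colon \cD^\alpha \to \cD^\beta$ be composition with $\Phi^{-1}$.
It extends to $\cN_0^\alpha \to \cN_0^\beta$ by (\ref{eq-n0}), acting as the identity on the other tensor factors.
For $k=1, 2$, it extends to $\cN_k^\alpha \to \cN_k^\beta$ by (\ref{eq-nk}), because $\Phi$ maps $s_k^{-1}(y)$ bijectively onto $s_k^{-1}(f(y))$.
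Tensoring with the identity of $P$ or $P_k$, we obtain isomorphisms $\cP^\alpha \to \cP^\beta$ and $\cM_k^\alpha \to \cM_k^\beta$ which agree on $\cP_k^\alpha$.
We denote all of them by $\theta$.
They scale the trace by $t$, and hence commute with the expectations onto $\cP_k$.

Let $y_1\cdots y_n$ be a product of elements of $\cP^\alpha \cup \bigcup_k\cM_k^\alpha$.
Split letters into their expectation onto the relevant $\cP_k^\alpha$ and the remainder, and multiply adjacent letters that lie in the same algebra.
By induction on the number of letters from the $\cM_k^\alpha$, this writes the product as an element of $\cP^\alpha$ plus a sum of reduced words.
Each step is compatible with $\theta$, so Lemma \ref{lem-free} gives
\[E_{\cP^\beta}(\theta(y_1)\cdots \theta(y_n))=\theta(E_{\cP^\alpha}(y_1\cdots y_n)).\]
Choose a faithful normal state $\psi$ on $\cP^\beta$.
The faithful normal states $\psi \circ \theta \circ E_{\cP^\alpha}$ and $\psi \circ E_{\cP^\beta}$ take equal values on corresponding products.
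Comparing their GNS representations, we see that $\theta$ extends to an isomorphism $\cM^\alpha \to \cM^\beta$.
It commutes with the expectations onto $\cP$, and hence scales the trace by $t$.
\end{proof}

\noindent {\bf Locating the vertex algebras.}
The next two lemmas are versions for the tree $T$ of \cite[Theorems 4.3 and 1.1]{ipp}.
We include proofs in the form that we need.

\begin{lem}\label{lem-t}
Let $Q\subset LG$ be a ${\rm II}_1$ factor with property (T), possibly with $1_Q\neq 1$.
Then $Q\prec LE_j$ for some $j\in J$.
\end{lem}

\begin{proof}
Suppose not.
Since $Q$ is non-amenable, we then have $Q\not\prec LH$ for every vertex stabilizer $H$.
Popa's criterion gives unitaries $y_n\in Q$ with $\Vert y_n\Vert_{\{ g\mid gv=w\}}\to 0$ for all vertices $v$, $w$.

For $0<\rho <1$, the kernel $\rho^{\dist(v, w)}$ on the vertices of a tree is positive definite.
Let $\cH$ be the Hilbert space spanned by unit vectors $\xi_v$ with these inner products, and define $\pi(g)\xi_v=\xi_{gv}$.
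Denote the canonical basis of $\ell^2G$ by $(\hat{h})_{h\in G}$.
The formulas $u_g(\xi \otimes \hat{h})=\pi(g)\xi \otimes \widehat{gh}$ and $(\xi \otimes \hat{h})u_g=\xi \otimes \widehat{hg}$ make $\cH\otimes \ell^2G$ an $LG$-bimodule.
Fix a vertex $o$, and put $\Xi =\xi_o\otimes \hat{1}$.
For $x\in LG$,
\[\Vert x\Xi -\Xi x\Vert^2=2\sum_{g\in G}|x(g)|^2(1-\rho^{\dist(o, go)})\to 0\quad \text{as}\ \rho \to 1.\]
Apply property (T) to the vector $1_Q\Xi 1_Q$, whose norm tends to $\Vert 1_Q\Vert_2$.
For some $\rho <1$, we obtain a $Q$-central unit vector $\zeta =1_Q\zeta 1_Q$.

Choose a unit vector $\zeta'=\sum_h\zeta_h\otimes \hat{h}$ with $\Vert \zeta -\zeta'\Vert <(1-\rho)/2$, where the sum is finite and each $\zeta_h$ is a finite linear combination of the $\xi_v$.
Choose a finite subtree $T_0$ such that all $\zeta_h$ and $\pi(h^{-1})\zeta_h$ lie in $\cH_0={\rm span}\{\, \xi_v\mid v\in T_0\,\}$.
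For $g\in G$, the $\hat{g}$-component of $\zeta'y_n$ lies in $\cH_0$, and that of $y_n\zeta'$ lies in $\pi(g)\cH_0$.

Let $S=\{\, g\in G\mid gT_0\cap T_0\neq \emptyset \,\}$.
The part of $y_n\zeta'$ supported on $S$ has norm at most $\sum_h\Vert \zeta_h\Vert \Vert y_n\Vert_{Sh^{-1}}$, which tends to $0$.
For $g\notin S$, let $w\in T_0$ and $w'\in gT_0$ be the endpoints of the shortest path between the two subtrees.
Every geodesic from $T_0$ to $gT_0$ contains this path.
For $\xi \in \cH_0$ and $\xi'\in \pi(g)\cH_0$, we thus have
\[|\langle \xi, \xi'\rangle |=\rho^{\dist(w, w')}|\langle \xi, \xi_w\rangle \langle \xi_{w'}, \xi'\rangle |\leq \rho \Vert \xi \Vert \Vert \xi'\Vert.\]
It follows that $\limsup_n|\langle \zeta'y_n, y_n\zeta'\rangle |\leq \rho$.
This is incompatible with $\langle \zeta y_n, y_n\zeta \rangle =1$ and the choice of $\zeta'$.
\end{proof}

\begin{lem}\label{lem-abs}
Let $Q\subset \cP$ be a non-amenable ${\rm II}_1$ factor, and let $x\in 1_Q\cM$.
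Suppose that for each unitary $y\in Q$, there is a contraction $y'\in \cP$ with $yx=xy'$.
Then $x\in \cP$.
\end{lem}

\begin{proof}
The projections $1\otimes e_{ii}$ are central in $\cP$, so we can treat each matrix entry of $x$ separately.
We may thus assume that $Q\subset LE_i$, $x\in 1_QLG$ and $y'\in LE_j$.
We have to show that $\Vert x\Vert_S=0$ for $S=\{\, g\in G\mid gv_j\neq v_i\,\}$.

For $g\in S$, the group $E_i\cap gE_jg^{-1}$ is amenable.
Let $(y_n)$ be a sequence of unitaries of $Q$ given by Popa's criterion for these groups.
For $g, h\in S$, the set $E_i\cap hE_jg^{-1}$ is empty or a left coset of $E_i\cap gE_jg^{-1}$.
Hence
\[\Vert E_{LE_j}(u_h^*y_nu_g)\Vert_2=\Vert y_n\Vert_{E_i\cap hE_jg^{-1}}\to 0.\]
It follows that $\langle y_n\xi, \xi y_n'\rangle \to 0$ for every finitely supported $\xi \in \ell^2S$, and therefore for every $\xi \in \ell^2S$.
Now let $\xi$ be the orthogonal projection of $x$ onto $\ell^2S$.
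Since $E_iSE_j=S$, we have $1_Q\xi =\xi$ and $y_n\xi =\xi y_n'$.
Thus $\Vert \xi \Vert^2=\langle y_n\xi, \xi y_n'\rangle \to 0$.
\end{proof}

We will use the following consequence of comparison by the center-valued trace.
Every non-zero projection of $\cP=P\vt \cD$ dominates a non-zero projection that is equivalent in $\cP$ to some $p\otimes z$, where $\tau(p)^{-1}\in \N$ and $\Tr(z)$ is as small as we wish.

\begin{lem}\label{lem-one}
Let $\theta \colon \cM^\alpha \to \cM^\beta$ be an isomorphism, and put $\cQ=\theta(\cP^\alpha)$.
For every non-zero projection $q\in \cQ$, there is a non-zero partial isometry $v\in \cM^\beta$ with
\[\Tr(vv^*)<\infty,\qquad vv^*\in q\cQ q,\qquad v^*\cQ v\subset \cP^\beta.\]
The same holds with the roles of $\cQ$ and $\cP^\beta$ exchanged.
\end{lem}

\begin{proof}
We may assume that $q=\theta(p\otimes z)$ and $\Tr(q)\leq 1$.
Then $q$ is equivalent in the factor $\cM^\beta$ to a projection in a corner $LG_\beta \otimes e_{ii}$.
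Transport the property (T) factor $\theta(pPp\otimes z)$ to this corner, apply Lemma \ref{lem-t}, and multiply the resulting partial isometry on the right by $1\otimes e_{ij}$.
We obtain a non-zero projection $p'\leq p$ in $P$ and, for $Q=\theta(p'Pp'\otimes z)$, a normal $*$-homomorphism $\varphi \colon Q\to \cP^\beta$ and a non-zero partial isometry $v\in 1_Q\cM^\beta \varphi(1_Q)$ with $xv=v\varphi(x)$ for all $x\in Q$.

The projection $vv^*$ commutes with $Q$.
By Lemma \ref{lem-comm} and (\ref{eq-corner}), it lies in $\theta(p'\otimes \cD^\alpha z)\subset q\cQ q$.
For $y\in \theta(\cD^\alpha)$, the element $v^*yv$ commutes with the non-amenable factor $\varphi(Q)$, so it lies in $\cP^\beta$ by Lemma \ref{lem-abs}.
Hence $v^*xyv=\varphi(x)v^*yv\in \cP^\beta$ for all $x\in Q$.
The products $xy$ span a weakly dense subspace of $1_Q\cQ 1_Q$, so $v^*\cQ v\subset \cP^\beta$.
For the last assertion, apply this argument to $\theta^{-1}$.
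\end{proof}

\begin{prop}\label{prop-rigid}
Any isomorphism $\theta \colon \cM^\alpha \to \cM^\beta$ becomes the identity on $P$ after composition with an inner automorphism.
\end{prop}

\begin{proof}
We claim that for each non-zero projection $z_0\in \cD^\alpha$, there is a non-zero $v\in \theta(z_0)\cM^\beta$ with $\theta(x)v=vx$ for all $x\in P$.
This claim is unaffected if $\theta$ is composed with an inner automorphism, and we do so several times.
We keep the notation $\cQ=\theta(\cP^\alpha)$.

Apply Lemma \ref{lem-one} to $\theta(z_0)$.
The resulting partial isometry has finite support, so it extends to a unitary.
We may therefore assume that there is a non-zero projection $q_0\in \cQ\cap \cP^\beta$ with
\[q_0\leq \theta(z_0),\qquad q_0\cQ q_0\subset q_0\cP^\beta q_0.\]
Taking relative commutants in $q_0\cM^\beta q_0$, we get $\cD^\beta q_0\subset \theta(\cD^\alpha)q_0\subset \cQ$.

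We show that equality holds on a smaller corner.
By Lemma \ref{lem-one}, there is a non-zero partial isometry $w$ with $ww^*\in q_0\cP^\beta q_0$ and $w^*\cP^\beta w\subset \cQ$.
Choose $m\in \N$ and a non-zero projection $q_1\in \cD^\beta q_0$ such that the center-valued trace of $ww^*$ in $q_0\cP^\beta q_0$ is at least $q_1/m$.
Since $q_1$ belongs to the type ${\rm II}_1$ algebra $q_0\cQ q_0$, it is the sum of $m$ equivalent projections of that algebra.
Each of them has center-valued trace $q_1/m$ in $q_0\cP^\beta q_0$, and so is subequivalent to $ww^*$ in $\cP^\beta$.
Under one of them, choose a non-zero projection $q\in \cQ$ equivalent in $\cQ$ to some $\theta(p\otimes z)$ with $\tau(p)^{-1}\in \N$.
Multiplying $w$ on the left by a partial isometry of $\cP^\beta$, we may assume that $ww^*=q$.

The algebra $q\cQ q$ contains a unital copy $Q$ of $pPp$.
For each unitary $y\in Q$, we have $yw=w(w^*yw)$, and $w^*yw\in \cQ$ because $y\in \cP^\beta$.
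Lemma \ref{lem-abs}, transported by $\theta$, shows that $w\in \cQ$.
Hence $q\cP^\beta q=w(w^*\cP^\beta w)w^*\subset \cQ$, that is,
\[q\cQ q=q\cP^\beta q.\]
After conjugating by a unitary of $\cQ$, we may assume that $q=\theta(p\otimes z)$.
Note that $z\leq z_0$.

Now $\theta$ maps $pPp\vt \cD^\alpha z$ onto $q(P\vt \cD^\beta)q$.
On the centers it induces an isomorphism $\cD^\alpha z\simeq \cD^\beta z'$, where $z'$ is the central support of $q$ in $\cP^\beta$.
Disintegrating over the center (\cite[Section IV.8]{tak}), we obtain a measurable field of isomorphisms $pPp\to q(\xi)Pq(\xi)$, where $\xi$ runs through the subset of $W^\beta$ corresponding to $z'$.
Since $\cF(P)=\{ 1\}$, we have $\tau(q(\xi))=\tau(p)$.
After conjugating by a unitary of $\cP^\beta$, we may thus assume that $q=p\otimes z'$, and the field consists of automorphisms of $pPp$.
They are all inner by Lemma \ref{lem-gamma} (a), since $P$ is a matrix algebra over $pPp$.
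The map from the unitary group of $pPp$ onto $\Aut(pPp)$ is a continuous surjective homomorphism of Polish groups, so it has a Borel section.
After one more conjugation, we therefore have $\theta(x\otimes z)=x\otimes z'$ for all $x\in pPp$.
Choose matrix units $(f_{ab})$ in $P$ with $f_{11}=p$ and $\sum_af_{aa}=1$.
The element
\[v=\sum_a\theta(f_{a1}\otimes z)(f_{1a}\otimes z')\]
satisfies $vv^*=\theta(z)$ and $\theta(x)v=vx$ for all $x\in P$.
This proves the claim.

Consider the relative commutant of $\{\, {\rm diag}(\theta(x), x)\mid x\in P\,\}$ in the algebra of $2\times 2$ matrices over $\cM^\beta$.
Its two diagonal projections are abelian by Lemma \ref{lem-comm}.
By the claim for $\theta$ and for $\theta^{-1}$, both have central support $1$.
They are therefore equivalent, which gives a unitary $u\in \cM^\beta$ with $\theta(x)u=ux$ for all $x\in P$.
\end{proof}

\noindent {\bf From isomorphisms to conjugacies.}
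Let $\theta \colon \cM^\alpha \to \cM^\beta$ be an isomorphism with $\Tr \circ \theta =t\Tr$.
By Proposition \ref{prop-rigid}, we may assume that $\theta$ is the identity on $P$.
Lemma \ref{lem-comm} then gives $\theta(\cD^\alpha)=\cD^\beta$ and $\theta(\cM_k^\alpha)=\cM_k^\beta$ for $k=0, 1, 2$.
On $\cD^\alpha$, the map $\theta$ is composition with $\Phi^{-1}$ for an isomorphism $\Phi \colon W^\alpha \to W^\beta$ that scales the measure by $t$.
By (\ref{eq-base}), there are non-singular isomorphisms $f_1, f_2\colon Y^\alpha \to Y^\beta$ with $s_k\circ \Phi =f_k\circ s_k$ for $k=1, 2$.

Next, $\theta$ respects the inclusion of abelian algebras
\[\cZ(P_0)\vt \cD\subset \cZ(P_0)\vt \cZ(\cN_0)=\cZ(\cM_0),\]
and is the identity on $\cZ(P_0)$.
By (\ref{eq-n0}), the conditional measures of this inclusion consist of exactly $d$ atoms over $W_d$, and are non-atomic over $W_\infty$.
It follows that $\Phi(W_d^\alpha)=W_d^\beta$ for every $d\in \N$.
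By (W2), on $W_d^\alpha$ we have
\[f_2\circ \alpha(\lambda_d)\circ s_1=f_2\circ s_2=s_2\circ \Phi =\beta(\lambda_d)\circ s_1\circ \Phi =\beta(\lambda_d)\circ f_1\circ s_1.\]
Hence $f_2\circ \alpha(\lambda)=\beta(\lambda)\circ f_1$ for all $\lambda \in \Lambda$.
Taking $\lambda =\lambda_1$ gives $f_1=f_2$, so this map is equivariant.
By (W1) and (W2), the map $s_1$ identifies $(W_1, \omega)$ with $(Y, \eta/2)$.
Thus $f_1$ is a conjugacy of modulus $t$.

Together with Lemma \ref{lem-comm} and Proposition \ref{prop-suff}, this establishes Theorem \ref{thm-main}.


\section{Proof of Theorem \ref{thm-borel}}\label{sec-borel}

We take $\Lambda =\Z$ and $I=\{ 1\}$, so that $(Y, \eta)=(X, \mu)$.
An action is identified with its generator in the Polish group $\Aut(X, \mu)$ of measure-preserving transformations, endowed with the weak topology.
Let $\mathcal{E}$ be the Borel set of ergodic transformations, and let $\mathcal{E}_0$ be the set of those whose orbit equivalence relation is $\cR$.

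\medskip

\noindent {\bf A Borel choice of models.}
For $n\in \Z$, $a\in A$ and $\alpha \in \Aut(X, \mu)$, put
\[U_{n, a}(\alpha)=\{\, x\in X\mid \alpha^nx=x+a\,\}.\]
The map $U_{n, a}$ into the measure algebra of $(X, \mu)$ is Borel.
Indeed, it is the pointwise limit as $i\to \infty$ of the continuous maps $\alpha \mapsto \bigcup_C(\alpha^{-n}C\cap (C+a))$, where $C$ runs through the cylinders of length $i$.
We have $\alpha \in \mathcal{E}_0$ if and only if $\bigcup_aU_{1, a}(\alpha)$ is conull and $\bigcup_nU_{n, a}(\alpha)$ is conull for every $a$.
The set $\mathcal{E}_0$ is therefore Borel.

\begin{lem}\label{lem-dye}
There is a Borel map $\mathcal{E}\to \mathcal{E}_0$ sending each transformation to a conjugate of it.
\end{lem}

\begin{proof}
Let $\Omega$ be the Borel set of pairs $(\alpha, \varphi)\in \mathcal{E}\times \Aut(X, \mu)$ with $\varphi \alpha \varphi^{-1}\in \mathcal{E}_0$.
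Its projection to $\mathcal{E}$ is onto by Dye's theorem.
The group of automorphisms of $\cR$ has a Polish group topology for which its inclusion in $\Aut(X, \mu)$ is continuous (\cite[Section 6]{kechris}).
It acts on $\Omega$ by $\psi(\alpha, \varphi)=(\alpha, \psi \varphi)$, and the orbits are exactly the fibers over $\mathcal{E}$.
The orbit equivalence relation is thus smooth.
By Burgess's theorem, a Borel action of a Polish group on a standard Borel space with smooth orbit equivalence relation has a Borel transversal (\cite{burgess}, \cite[Section 5.4]{gao}).
The projection from this transversal to $\mathcal{E}$ is a Borel bijection, so it has a Borel inverse $\alpha \mapsto (\alpha, \varphi_\alpha)$.
The map $\alpha \mapsto \varphi_\alpha \alpha \varphi_\alpha^{-1}$ is as required.
\end{proof}

\noindent {\bf A Borel choice of presentations.}
Let $\alpha$ range over $\mathcal{E}_0$.
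Each clopen set $U_{n, a}(\alpha)[i]$ is a Borel function of $\alpha$.
The set $K_j$ is the intersection of a sequence of such sets and the complement of one of them.
By compactness, for a finite subgroup $F<B$, the set $F^\perp$ misses $K_j\times \{ 1\}$ if and only if this already holds with $K_j$ replaced by one of the finite partial intersections.
For fixed $j$ and $F$, the condition $F\in \cO(K_j)$ is therefore Borel in $\alpha$.

The presentation of $G_\alpha$ depends on $\alpha$ only through the groups $H(K_j, d)$.
Each is a subgroup of the fixed group $H(\emptyset, d)$, and by the preceding paragraph it depends on $\alpha$ in a Borel way.
Take as generators the letters $g_{j, k}$ and the elements of the vertex groups obtained when every $K_j$ is replaced by $\emptyset$.
Take as relations those defining $G_\alpha$, including the multiplication tables of its vertex groups, and declare all unused generators trivial.
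We obtain a presentation of $G_\alpha$ on a fixed countable set of generators, whose set of relators is a Borel function of $\alpha$.
The normal closure of the relators in the free group is then also a Borel function of $\alpha$.
Fix an enumeration of the free group, and list the cosets in the order in which they first appear.
This realizes $G_\alpha$ as a group structure on $\N$ which is a Borel function of $\alpha$.

Composing with the map of Lemma \ref{lem-dye}, we obtain a Borel map from $\mathcal{E}$ into the space of ICC groups.
By Theorem \ref{thm-main} with $t=1$, two ergodic transformations are conjugate if and only if their images are $W^*$-equivalent.
Conjugacy on $\mathcal{E}$ is not classifiable by countable structures (\cite{hjorth}, \cite{fw}), and hence neither is $W^*$-equivalence.

This establishes Theorem \ref{thm-borel}.


\end{document}
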